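\documentclass[11pt,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{booktabs}
\usepackage{hyperref}

\renewcommand*{\ge}{\geqslant}
\renewcommand*{\le}{\leqslant}
\newcommand*{\bigO}{\mathcal{O}}
\newcommand*{\E}{\mathbb{E}}
\newcommand*{\cF}{\mathcal{F}}
\DeclareMathOperator{\lev}{lev}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{Colouring degenerate graphs with a forbidden clique}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Martinsson proved Harris's conjecture that triangle-free $d$-degenerate graphs have fractional chromatic number $\bigO(d/\log d)$. Brada\v{c}, Fox, Steiner, Sudakov, and Zhang then showed that forbidding $K_r$ saves at most the $(r-2)$-fold iterated logarithm of $d$.

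We prove that this iterated logarithm can always be saved, which determines the extremal value for all $r$ and $d$ up to an absolute constant factor. We deduce a bound on the list chromatic number. It implies that $K_r$-free $d$-degenerate graphs of chromatic number $d+1$ have exponentially many vertices, settling a problem of the same authors. For $r\ge4$ we construct such graphs on $\exp(\bigO(d\log^3 d))$ vertices.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The greedy algorithm uses at most $\Delta+1$ colours on a graph of maximum degree $\Delta$, and at most $d+1$ colours on a $d$-degenerate graph. A basic question is how much can be saved when a clique $K_r$ is forbidden. For the maximum degree the answer is a logarithmic factor. Johansson~\cite{Joh96a} proved this for triangles, and Molloy~\cite{Mol19} sharpened his bound to $(1+o(1))\Delta/\log\Delta$. The bound $\bigO_r(\Delta/\log\Delta)$ for every $r$ was conjectured by Alon, Krivelevich, and Sudakov~\cite{AKS99}, and a proof has recently appeared in~\cite{Ope26}.

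For degeneracy nothing can be saved in general. The constructions of Zykov~\cite{Zyk49} and Tutte~\cite{Des54} give triangle-free $d$-degenerate graphs of chromatic number $d+1$. These graphs are enormous, however, and their fractional chromatic numbers are much smaller than $d$. This leaves two problems: to find the supremum $F_r(d)$ of the fractional chromatic numbers of $K_r$-free $d$-degenerate graphs, and to find the least order $f_r(d)$ of such a graph with chromatic number $d+1$.

There has been much progress for $r=3$. Harris~\cite{Har19} conjectured that $F_3(d)=\bigO(d/\log d)$, and Martinsson~\cite{Mar25} proved this. Dhawan~\cite{Dha26} extended the result to graphs whose neighbourhoods have bounded chromatic number, and Allen, Dhawan, and Noel~\cite{ADN26} obtained sharp bounds for large girth. Addressing a problem of Fox, Brada\v{c}, Fox, Steiner, Sudakov, and Zhang~\cite{BFSSZ26} showed that triangle-free $d$-degenerate graphs on $n\le e^{cd}$ vertices have chromatic number $\bigO(d/\log(d/\log n))$. In particular, $f_3(d)\ge e^{\Omega(d)}$.

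Larger cliques behave differently. Writing $\log^{(k)}$ for the $k$-fold iterated logarithm, Brada\v{c} et al.\ proved that
\begin{equation}\label{eq:known}
F_r(d)=\Omega_r\bigl(d/\log^{(r-2)}d\bigr),
\end{equation}
so the analogue of Harris's conjecture is false already for $K_4$. Thus the logarithmic savings known in terms of degrees (see also~\cite{DDMNS26}) cannot carry over. They identified~\eqref{eq:known} as an obstacle to their method, and left open whether $f_r(d)$ is at least exponential in $d$ when $r\ge4$. We are not aware of an earlier proof that $F_r(d)=o(d)$ for any $r\ge4$.

\subsection{Definitions}

Graphs are finite and simple, and logarithms are natural. An ordering of the vertices of a graph is \emph{$d$-degenerate} if each vertex has at most $d$ earlier neighbours, and a graph is \emph{$d$-degenerate} if it has such an ordering. Given an ordering, $u\to v$ means that $uv$ is an edge and $u<v$.

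The \emph{fractional chromatic number} $\chi_f(G)$ is the least $k$ for which some random independent set $I$ satisfies $\Pr(v\in I)\ge1/k$ for all $v$. By linear programming duality, there is a probability measure on $V(G)$ in which every independent set has measure at most $1/\chi_f(G)$. The \emph{list chromatic number} $\chi_\ell(G)$ is the least $k$ such that, whenever each vertex is given a list of at least $k$ colours, $G$ can be properly coloured from these lists. Recall that $\chi_f\le\chi\le\chi_\ell$.

It is convenient to truncate iterated logarithms at $1$. For $x>0$ we put
\[
\log^{(0)}x=x,\qquad \log^{(k+1)}x=\max\bigl\{1,\log(\log^{(k)}x)\bigr\}.
\]
We write $\exp^{(k)}$ for the $k$-fold iterated exponential.

\subsection{Results}

Table~\ref{table} compares our bounds with the earlier ones. Our main result is that~\eqref{eq:known} is tight. The constants do not depend on $r$, which may therefore grow with $d$.

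\begin{table}
\centering
\small
\caption{Bounds for $K_r$-free $d$-degenerate graphs, for fixed $r\ge4$}\label{table}
\begin{tabular}{lll}
\toprule
Quantity & Earlier bound & This paper\\
\midrule
$F_r(d)$, from below & $\Omega_r(d/\log^{(r-2)}d)$ \cite{BFSSZ26} & $d/(8\log^{(r-2)}d)$\\
$F_r(d)$, from above & $d+1$ & $360\,d/\log^{(r-2)}d$\\
$\chi_\ell$ on $n$ vertices, from above & $d+1$ & $\bigO(d/\log^{(r-2)}(d/\log n))$\\
$\log f_r(d)$, from below & & $\Omega_r(d)$\\
$\log f_r(d)$, from above & $\bigO(d^{(r-1)/(r-2)}\log d)$ \cite{BFSSZ26} & $\bigO(d\log^3d)$\\
\bottomrule
\end{tabular}
\end{table}

\begin{theorem}\label{thm:frac}
For all integers $r\ge3$ and $d\ge1$,
\[
\frac{d}{8\log^{(r-2)}d}\le F_r(d)\le\frac{360\,d}{\log^{(r-2)}d}.
\]
\end{theorem}

In particular, for $r=r(d)$, forbidding $K_r$ forces the fractional chromatic number to be $o(d)$ exactly when $\log^*d-r\to\infty$. Here $\log^*d$ is the least $k$ with $\log^{(k)}d=1$.

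Our second result gives a comparable saving for proper colourings, even from lists, when the graph is not too large. It extends the triangle-free theorem of Brada\v{c} et al.\ to every clique.

\begin{theorem}\label{thm:list}
There is an absolute constant $C$ such that, for all integers $r\ge3$, $d\ge1$ and $n\ge3$, every $K_r$-free $d$-degenerate graph $G$ on $n$ vertices satisfies
\[
\chi_\ell(G)\le\frac{Cd}{\log^{(r-2)}(d/\log n)}.
\]
\end{theorem}

The exponential lower bound on $f_r(d)$ follows at once. We complement it with a construction, and so determine $\log f_r(d)$ up to a polylogarithmic factor.

\begin{theorem}\label{thm:order}
For every $r\ge4$ there is a constant $c_r>0$ such that, for all $d\ge2$,
\[
\exp(c_rd)\le f_r(d)\le\exp\bigl(\bigO(d\log^3d)\bigr).
\]
\end{theorem}

Finally, for the fractional chromatic number it is enough that cliques are scarce.

\begin{corollary}\label{cor:sparse}
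Let $r\ge3$ and $1\le t\le d$ be integers. Suppose that $G$ has a $d$-degenerate ordering in which the earlier neighbours of each vertex span at most $(d/t)^{r-1}$ copies of $K_{r-1}$. Then $\chi_f(G)\le2880\,d/\log^{(r-2)}t$.
\end{corollary}

\section{Proof Ideas and Tools}\label{sec:ideas}

Our starting point is the dichotomy with which Davies and Illingworth~\cite{DI22} bounded the chromatic and list chromatic numbers of $n$-vertex triangle-free graphs. Where degrees are small, a theorem of Johansson--Molloy type saves a logarithm. Where degrees are large, neighbourhoods make good colour classes. For fractional colouring, the second alternative says that a random neighbourhood is likely to contain any given vertex of large degree~\cite{CdKP20,DI22}. We apply this dichotomy inside the neighbourhood of each vertex, and run both alternatives within one random process.

The process builds on Martinsson's~\cite{Mar25}, with weights capped as in~\cite{BFSSZ26}. In its simplest form, every vertex starts with weight $\lambda/d$ and the vertices are visited in order. The vertex $u$ becomes \emph{active} with probability equal to its current weight. If it does, then it joins the independent set and its later neighbours receive weight zero. If not, then their weights are increased so that each weight is a martingale. This works provided the weights typically stay small, and that is governed by the correlation between the weights of adjacent vertices. In a triangle-free graph no step changes both ends of an edge, so there is no correlation.

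Now suppose that $G$ is only $K_4$-free, so that each $N(u)$ induces a triangle-free graph. Divide the later neighbours $v$ of $u$ according to their degree into the earlier part of $N(u)$. If this degree is small, then the weights of $u$ and $v$ are nearly uncorrelated, and we treat $v$ as before. The vertices $v$ of large degree are covered by the set $N(x)\cap N(u)$, for a random earlier neighbour $x$ of $u$, with reasonable probability. This set is independent. When $u$ is active, we sometimes decline to use it and instead concentrate the weight of these vertices on that random set. This compensates for the occasions on which they receive weight zero, and it creates no positive correlation along any edge. The device of moving weight onto an independent subset of a neighbourhood goes back to Johansson's work on locally colourable graphs~\cite{Joh96b} (see~\cite{BGG18,Dha26}).

Edges of the second kind can still inherit a correlation factor of $e^{\bigO(\lambda)}$ from edges of the first kind. Consequently weights can grow by a factor $\exp(e^{\bigO(\lambda)})$, and so we can afford $\lambda$ of order $\log\log d$.

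For general $r$ we repeat the dichotomy to obtain $r-2$ \emph{levels} of edges. Roughly, $u\to v$ has level $j$ if $j$ is largest such that $v$ is reasonably likely to be adjacent to all of a random $j$-clique ending at $u$. The central point is that edges of level $j$ can substantially correlate the ends of an edge only if that edge has level greater than $j$. There is therefore no feedback, and each level costs one exponential. To make this exact, we define the random cliques and the levels from the history of the process. The outcome is the following lemma.

\begin{lemma}\label{lem:main}
Let $r\ge3$ be an integer, let $\lambda\ge1$, and let $d\ge D\coloneqq\exp^{(r-2)}(90\lambda)$ be real. Let $G$ be a $K_r$-free graph with a $d$-degenerate ordering. Then $G$ has a random independent set $I$ such that
\begin{enumerate}[\upshape(i)]
\item $\Pr(v\in I)\ge\lambda/(4d)$ for every vertex $v$, and
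\item $\Pr(u,v\in I)\le\Pr(u\in I)\cdot D/(2d)$ for all vertices $u<v$.
\end{enumerate}
\end{lemma}

Property (i) gives the upper bound in Theorem~\ref{thm:frac}. For Theorem~\ref{thm:list} we sample many such sets, as in~\cite{BFSSZ26}. Property (ii) supplies enough concentration to halve the degeneracy of the uncoloured graph, and we then repeat. To share the lists between the repetitions we use a standard Chernoff bound~\cite[Thm.~2.1]{JLR00}: a binomial random variable $X$ with mean $\mu$ satisfies
\begin{equation}\label{eq:chernoff}
\Pr(X\le\mu/2)\le e^{-\mu/8}.
\end{equation}

The construction for Theorem~\ref{thm:order} uses Ramsey graphs.

\begin{theorem}[Kim~\cite{Kim95}]\label{thm:kim}
For all sufficiently large $n$, there is a triangle-free graph on $n$ vertices with independence number at most $9\sqrt{n\log n}$.
\end{theorem}

Call a set of vertices \emph{rainbow} if its members have distinct colours. We also need the following fact from~\cite{ACC21}.

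\begin{lemma}\label{lem:rainbow}
Every properly coloured triangle-free graph $H$ contains a rainbow independent set of size at least $\chi(H)/2$.
\end{lemma}

To see this, choose a vertex and delete both its neighbourhood and its colour class. The chromatic number drops by at most two, and induction applies.

\section{The Proofs}\label{sec:proofs}

We begin with the random process, from which all of our colouring bounds are derived.

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Put $s_1=1$ and $b_1=2$, and for $1\le j\le r-2$ define
\begin{equation}\label{eq:params}
a_j=2^{j+2}\lambda e^{s_j},\qquad b_{j+1}=2^{2j+1}a_jb_j,\qquad s_{j+1}=s_j+a_jb_j.
\end{equation}
We first bound these numbers. We have $s_2=1+16e\lambda$, so $44\le s_2\le45\lambda$. For $1\le j\le r-3$, the number $y=s_{j+1}$ satisfies $y\ge a_jb_j\ge2^{j+3}\lambda$. Hence $b_{j+1}\le y^3$ and $a_{j+1}\le ye^y$, and so
\[
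2s_{j+2}\le2y+2y^4e^y\le e^{2y}=\exp(2s_{j+1}).
\]
It follows that $2s_{r-1}\le\exp^{(r-3)}(90\lambda)$. Since $8\lambda\le s_{r-1}$, we obtain
\begin{equation}\label{eq:D}
8\lambda e^{s_{r-1}}\le e^{2s_{r-1}}\le D.
\end{equation}

\smallskip
\noindent\emph{The process.}
If $\nu$ is a measure on the cliques of $G$, let $\nu[v]$ be the total mass of the cliques contained in $N(v)$. Let $\nu[u,v]$ be the total mass of those contained in $N(u)\cap N(v)$.

We visit the vertices in order. The visit to $u$ defines a number $p(u)\in[0,1/2]$ and, for $1\le j\le r-1$, a measure $\nu_j^u$ on the $j$-vertex cliques whose last vertex is $u$. For each $v$ with $u\to v$, it also defines a level $\lev(u,v)\in\{1,\dots,r-2\}$ and a multiplier $M_u(v)\ge0$. We put $M_u(v)=1$ for all other $v$. The visit has four steps.

\begin{enumerate}[(1)]
\item Let $N_j(u)=\{x: x\to u,\ \lev(x,u)=j\}$. The \emph{weight} and the \emph{loads} of $u$ are
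\[
w(u)=\frac{\lambda}{d}\prod_{x<u}M_x(u),\qquad X_j(u)=\sum_{x\in N_j(u)}p(x)\quad(1\le j\le r-2).
\]
Call $u$ \emph{good} if $w(u)\le D/(2d)$ and $X_j(u)\le a_j$ for every $j$. Put $p(u)=w(u)$ if $u$ is good, and $p(u)=0$ otherwise.

\item Let $\nu_1^u$ be the unit mass on $\{u\}$. If $u$ is not good, let the other measures be zero. If $u$ is good, then for $1\le j\le r-2$ and each $j$-vertex clique $Q$ of earlier neighbours of $u$, put
\begin{equation}\label{eq:nu}
\nu_{j+1}^u(Q\cup\{u\})=\frac{1}{2^{j+1}a_j}\sum_{x\in N_j(u)}p(x)\,\frac{\nu_j^x(Q)}{\nu_j^x[u]}.
\end{equation}
The denominators are positive by step (3) of the earlier visits. The total mass of $\nu_{j+1}^u$ is $X_j(u)/(2^{j+1}a_j)\le2^{-(j+1)}$.

\item For $u\to v$, let $\lev(u,v)$ be the largest $j\le r-2$ such that $\nu_j^u[v]\ge1/b_j$. This exists because $\nu_1^u[v]=1$.

\item Make $u$ \emph{active} with probability $p(u)$. If $u$ is active then, independently for each $2\le j\le r-2$, draw at most one $j$-vertex clique, each clique $Q$ being drawn with probability $\nu_j^u(Q)$. Put $u$ in $I$ if it is active and no clique at all is drawn.

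If $\lev(u,v)=1$, let $M_u(v)=0$ when $u$ is active and $M_u(v)=1/(1-p(u))$ when it is not. If $\lev(u,v)=j\ge2$, let
\[
M_u(v)=
\begin{cases}
1&\text{if $u$ is not active,}\\
1/\nu_j^u[v]&\text{if $u$ is active and draws a $j$-vertex clique in $N(v)$,}\\
0&\text{otherwise.}
\end{cases}
\]
\end{enumerate}

Let $\cF_u$ be the history before the visit to $u$. Everything defined in steps (1)--(3) of that visit is determined by $\cF_u$.

If $u\in I$ and $u\to v$, then $M_u(v)=0$ and so $p(v)=0$. Hence $I$ is independent. An active vertex draws some clique with probability at most $\sum_{j\ge2}2^{-j}=1/2$, so
\begin{equation}\label{eq:select}
p(v)/2\le\Pr(v\in I\mid\cF_v)\le p(v)\le D/(2d).
\end{equation}
This proves (ii), and reduces (i) to showing that $\E\,p(v)\ge\lambda/(2d)$.

\smallskip
\noindent\emph{Correlations.}
By construction, $\E(M_x(v)\mid\cF_x)=1$ for all $x$ and $v$. For vertices $x<u\le v$, define
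\[
c_x(u,v)=b_j\,p(x)\,\frac{\nu_j^x[u,v]}{\nu_j^x[u]}\qquad\text{if }x\in N_j(u),
\]
and $c_x(u,v)=0$ if $x$ is not adjacent to $u$. We claim that
\begin{equation}\label{eq:onestep}
\E\bigl(M_x(u)M_x(v)\mid\cF_x\bigr)\le1+c_x(u,v).
\end{equation}
The left side equals $1$ unless $x$ is adjacent to both $u$ and $v$, so suppose that it is, and write $p=p(x)$. There are four cases.
\begin{itemize}
\item If exactly one of the two edges has level $1$, then the left side is $(1-p)\cdot\frac1{1-p}=1$.
\item If they have distinct levels, both at least $2$, then given that $x$ is active the multipliers are independent with mean $1$. The left side is again $1$.
\item If both have level $1$, then the left side is $1/(1-p)\le1+2p=1+c_x(u,v)$.
\item If both have level $j\ge2$, then $\nu_j^x[v]\ge1/b_j$ and the left side is
\[
1-p+p\,\frac{\nu_j^x[u,v]}{\nu_j^x[u]\,\nu_j^x[v]}\le1+c_x(u,v).
\]
\end{itemize}
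This proves~\eqref{eq:onestep}. Note that the last two cases allow $u=v$.

Let $C_j(u,v)=\sum_{x\in N_j(u)}c_x(u,v)$ and $C(u,v)=\sum_{j=1}^{r-2}C_j(u,v)$. For $u\le v$,
\[
w(u)w(v)e^{-C(u,v)}=\frac{\lambda^2}{d^2}\prod_{x<u}\bigl(M_x(u)M_x(v)e^{-c_x(u,v)}\bigr)\prod_{u\le x<v}M_x(v).
\]
The factor indexed by $x$ is non-negative and is determined by the end of the visit to $x$. Since $c_x(u,v)$ is determined by $\cF_x$, inequality~\eqref{eq:onestep} shows that this factor has expectation at most $1$ given $\cF_x$. Therefore
\begin{equation}\label{eq:super}
\E\bigl(w(u)w(v)e^{-C(u,v)}\bigr)\le\lambda^2/d^2.
\end{equation}

We next bound $C(u,v)$. As $\nu_j^x[u,v]\le\nu_j^x[u]$, we always have
\begin{equation}\label{eq:crude}
C_j(u,v)\le b_jX_j(u).
\end{equation}
Now suppose that $u$ is good and that $u\to v$ has level $i$. For $j<i$, inequality~\eqref{eq:crude} gives $C_j(u,v)\le a_jb_j$. For $j\ge i$ we have $\nu_{j+1}^u[v]<1/b_{j+1}$. When $j<r-2$ this holds by the definition of the level. When $j=r-2$ it holds because $N(v)$ contains no clique on $r-1$ vertices. Since $u\in N(v)$, a clique $Q\cup\{u\}$ lies in $N(v)$ exactly when $Q$ does. So~\eqref{eq:nu} and~\eqref{eq:params} give, for $j\ge i$,
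\[
C_j(u,v)=2^{j+1}a_jb_j\,\nu_{j+1}^u[v]\le2^{-j}.
\]
Summing over $j$, we find that
\begin{equation}\label{eq:level}
C(u,v)\le1+\sum_{j<i}a_jb_j=s_i\qquad\text{if $u$ is good and $\lev(u,v)=i$.}
\end{equation}

\smallskip
\noindent\emph{Most of the weight is good.}
Fix a vertex $v$. As $\E\,w(v)=\lambda/d$, we may define a probability measure $\Pr_v$ whose expectation is $\E_vZ=(d/\lambda)\E(w(v)Z)$. Then
\[
\E\,p(v)=(\lambda/d)\Pr\nolimits_v(v\text{ is good}),
\]
and~\eqref{eq:super} says that $\E_v(w(u)e^{-C(u,v)})\le\lambda/d$ for all $u\le v$.

Only good vertices contribute to the loads of $v$, so~\eqref{eq:level} implies
\[
X_i(v)\le e^{s_i}\sum_{u:\,u\to v}w(u)e^{-C(u,v)}.
\]
The sum has at most $d$ terms, and hence $\E_vX_i(v)\le\lambda e^{s_i}=2^{-i-2}a_i$. By Markov's inequality, the $\Pr_v$-probability that $X_i(v)>a_i$ for some $i$ is at most $\sum_{i\ge1}2^{-i-2}=1/4$.

If $X_i(v)\le a_i$ for every $i$, then $C(v,v)\le s_{r-1}$ by~\eqref{eq:crude}. If $v$ nevertheless fails to be good, then $w(v)e^{-C(v,v)}>e^{-s_{r-1}}D/(2d)$. By Markov's inequality and~\eqref{eq:D}, this has $\Pr_v$-probability at most $2\lambda e^{s_{r-1}}/D\le1/4$.

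Thus $\Pr_v(v\text{ is good})\ge1/2$, and so $\E\,p(v)\ge\lambda/(2d)$, as required.
\end{proof}

For fixed $r$, the lower bound in Theorem~\ref{thm:frac} is the result~\eqref{eq:known} of Brada\v{c} et al. We include a short proof, by a construction in the style of Zykov, to show that the constant can be taken independent of $r$.

\begin{proof}[Proof of Theorem~\ref{thm:frac}]
If $\log^{(r-2)}d<90$, then the upper bound follows from $F_r(d)\le d+1$. Otherwise, apply Lemma~\ref{lem:main}(i) with $\lambda=(\log^{(r-2)}d)/90$, for which $D=d$.

For the lower bound, write $k=F_r(d)$ and note that $F_2$ is identically $1$. We claim that every integer $1\le m<d$ satisfies
\begin{equation}\label{eq:rec}
F_{r-1}(d-m)\le ke^{-m/k}.
\end{equation}
Let $H$ be $K_r$-free and $d$-degenerate, and let $H'$ be $K_{r-1}$-free and $(d-m)$-degenerate. Take disjoint copies $H_1,\dots,H_m$ of $H$. For every set $S$ consisting of one vertex from each copy, add a new copy of $H'$ and join it completely to $S$. As $S$ is independent, the resulting graph is $K_r$-free. It is also $d$-degenerate, so it has a random independent set $I$ that contains each vertex with probability at least $1/k$.

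The set $I$ can meet the copy of $H'$ joined to $S$ only when $I\cap S=\varnothing$. Conditioning on this event shows that $\chi_f(H')\le k\Pr(I\cap S=\varnothing)$ for every $S$.

Let $h=\chi_f(H)$, and take a probability measure $\pi_i$ on $V(H_i)$ in which independent sets have measure at most $1/h$. Then $Y_i=\pi_i(I\cap V(H_i))$ satisfies $Y_i\le1/h$ and $\E\,Y_i\ge1/k$. Averaging over $S$ with respect to the product of the $\pi_i$ gives
\[
\frac{\chi_f(H')}{k}\le\E\prod_{i=1}^m(1-Y_i)\le\Bigl(1-\frac1h\Bigr)^m+\sum_{i=1}^m\E\Bigl(\frac1h-Y_i\Bigr)\le e^{-m/h}+\frac mh-\frac mk.
\]
Letting $h$ tend to $k$ and taking the supremum over $H'$ proves~\eqref{eq:rec}.

We now show that $\kappa=d/F_r(d)$ is at most $8\log^{(r-2)}d$, by induction on $r$ from the trivial case $r=2$. We may assume that $\kappa>8$, and so $d>8$. Take $m=\lfloor d/2\rfloor\ge d/3$. By induction and~\eqref{eq:rec},
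\[
8\log^{(r-3)}d\ge\frac{d-m}{F_{r-1}(d-m)}\ge\frac\kappa2\,e^{\kappa/3}\ge8e^{\kappa/8}.
\]
Taking logarithms completes the proof.
\end{proof}

For Theorem~\ref{thm:list} we first show how to halve the degeneracy.

\begin{lemma}\label{lem:halve}
Let $r$, $\lambda$, $D$, $d$ and $G$ be as in Lemma~\ref{lem:main}. Suppose that $G$ has at most $n$ vertices, where $n\ge3$ and $d\ge D\log n$. Given lists of size at least $64d/\lambda$, there is a proper partial colouring of $G$ from the lists in which every vertex has at most $d/2$ uncoloured earlier neighbours.
\end{lemma}

\begin{proof}
Go through the colours one at a time. For the colour $c$, take a fresh sample $I_c$ from Lemma~\ref{lem:main}, and give $c$ to each uncoloured vertex of $I_c$ whose list contains it.

Fix a vertex $v$. Let $U_c$ be the set of earlier neighbours of $v$ that have $c$ in their list and are uncoloured when $c$ is reached, and let $Y_c=|I_c\cap U_c|$. Condition on the samples for the previous colours, and let $\mu$ be the conditional mean of $Y_c$. Lemma~\ref{lem:main} gives $\mu\ge\lambda|U_c|/(4d)$ and, since $|U_c|\le d$,
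\[
\E\,Y_c^2\le\mu+2\mu|U_c|\frac{D}{2d}\le2D\mu.
\]
Put $\theta=1/(2D)$. Using $e^{-z}\le1-z+z^2/2$ for $z\ge0$, we find that
\[
\E\,e^{-\theta Y_c}\le1-\theta\mu+\theta^2D\mu=1-\theta\mu/2\le\exp\bigl(-\theta\lambda|U_c|/(8d)\bigr).
\]
Applying this to each colour in turn shows that $Z=\sum_c(\lambda|U_c|/(8d)-Y_c)$ satisfies $\E\,e^{\theta Z}\le1$.

We always have $\sum_cY_c\le d$. If more than $d/2$ earlier neighbours of $v$ are never coloured, then $\sum_c|U_c|\ge32d^2/\lambda$ and so $Z\ge3d$. This has probability at most $e^{-3\theta d}\le n^{-3/2}$. A union bound over $v$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:list}]
Let $x=d/\log n$. Since $\chi_\ell(G)\le d+1$, we may assume that $\log^{(r-2)}x\ge180$, and in particular that $x\ge e^{180}$. Put $\lambda=(\log^{(r-2)}\sqrt x)/90$. By induction, $\log^{(k)}\sqrt x\ge\frac12\log^{(k)}x$ for all $k\ge1$. Hence
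\[
1\le(\log^{(r-2)}x)/180\le\lambda\le\log x\qquad\text{and}\qquad D=\exp^{(r-2)}(90\lambda)=\sqrt x.
\]

Let $d_i=d/2^i$, and let $m$ be least such that $d_m<D\log n=d/\sqrt x$. Define $q_i=64d_i/\lambda$ for $0\le i<m$, and $q_m=2d/\sqrt x$. Then
\[
q\coloneqq\sum_{i=0}^mq_i\le\frac{130\,d}{\lambda}\qquad\text{and}\qquad q_i\ge\frac{64\sqrt x\log n}{\log x}\ge4\log(nx)\quad\text{for all }i.
\]

Suppose that all lists have size at least $2q$. Independently assign each colour to one of the rounds $0,\dots,m$, choosing round $i$ with probability $q_i/q$. By~\eqref{eq:chernoff}, a given list has fewer than $q_i$ colours in round $i$ with probability at most $e^{-q_i/4}\le1/(nx)$. As $m+1<x$, there is an assignment in which every list has at least $q_i$ colours in round $i$, for every $i$.

Fix a $d$-degenerate ordering of $G$. For $i=0,\dots,m-1$ in turn, apply Lemma~\ref{lem:halve} to the subgraph induced by the uncoloured vertices, with $d_i$ in place of $d$ and using the colours of round $i$. After round $i$, the ordering of the uncoloured subgraph is $d_{i+1}$-degenerate. Since $q_m\ge d_m+1$, the colours of round $m$ suffice to finish greedily. Hence $\chi_\ell(G)\le\lceil2q\rceil=\bigO(d/\log^{(r-2)}x)$.
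\end{proof}

The construction in the next proof adapts a known strategy for forcing rainbow independent sets in on-line colouring~\cite{DK17}. Brada\v{c} et al.~\cite{BFSSZ26} showed how to turn such strategies into degenerate graphs. Our saving comes from presenting a whole Ramsey graph at each step, in place of a single vertex.

\begin{proof}[Proof of Theorem~\ref{thm:order}]
Suppose that an $n$-vertex $K_r$-free $d$-degenerate graph has chromatic number $d+1$. Theorem~\ref{thm:list} gives $\log^{(r-2)}(d/\log n)<C$, so $\log n\ge d/\exp^{(r-2)}(C)$. This is the lower bound.

For the upper bound it suffices to treat $r=4$. We build a graph by repeatedly adding a triangle-free $m$-degenerate graph, for some $m\ge0$, and joining it completely to an existing independent set of size at most $d-m$. Every graph built in this way is $K_4$-free and $d$-degenerate. Call a family of independent $j$-sets \emph{forcing} if every proper colouring of the current graph makes one of them rainbow. We start with no vertices, $j=0$, and the family $\{\varnothing\}$, and we increase $j$ in phases.

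Suppose that we have a forcing family of $j$-sets with $j<d$, and let $m=d-j$. If $m$ exceeds a suitable absolute constant, let $H$ be the graph from Theorem~\ref{thm:kim} on $\lfloor m^2/(200\log m)\rfloor$ vertices. Its independence number, and hence its maximum degree, is at most $m$. For smaller $m$, let $H$ be a single vertex. In both cases $H$ is $m$-degenerate, it has at most $d^2$ vertices, and $b=\lceil\chi(H)/4\rceil$ satisfies $b\le m$ and $b=\Omega(m/\log d)$. By Lemma~\ref{lem:rainbow}, every proper colouring of $H$ has a rainbow independent set of size $2b-1$.

For each member $I$ of the family we generate a tree of \emph{states} $(A,J)$, starting from $(\varnothing,\varnothing)$. In each state $A\subseteq I$, the set $J$ is disjoint from $I$, $|J|=|A|$, and $J\cup(I\setminus A)$ is independent. For each state, add a new copy of $H$ and join it completely to $A$. Then, for each independent $b$-set $R$ of this copy,
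\begin{itemize}
\item put the independent $(j+b)$-set $J\cup(I\setminus A)\cup R$ into the new family, and
\item for each $b$-set $B\subseteq I\setminus A$, generate the state $(A\cup B,J\cup R)$.
\end{itemize}

To see that the new family is forcing, consider a proper colouring and a rainbow member $I$ of the old family. Among its states in which $A$ and $J$ carry the same set of colours, choose one with $A$ as large as possible. The copy of $H$ for this state contains a rainbow independent set of size $2b-1$, which uses no colour of $A$. By the choice of $A$, fewer than $b$ of its colours appear on $I\setminus A$. So it has a $b$-subset $R$ that uses no colour of $I$, and $J\cup(I\setminus A)\cup R$ is rainbow.

The tree of states has depth at most $j/b$, and each state has at most $d^{3b}$ children. So each $I$ has at most $2d^{3j}$ states, and it gives rise to at most $2d^{3d}$ new sets and at most $2d^{3d}$ new vertices. Each phase multiplies $d-j$ by $1-\Omega(1/\log d)$, so we reach $j=d$ after $\bigO(\log^2d)$ phases. At that point both the graph and the family have size $\exp(\bigO(d\log^3d))$. Finally, for each member of the family, add a vertex joined to all of it. Every proper colouring of the resulting graph uses at least $d+1$ colours.
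\end{proof}

It remains to deduce Corollary~\ref{cor:sparse}, by the sampling argument used for triangles in~\cite{BFSSZ26}.

\begin{proof}[Proof of Corollary~\ref{cor:sparse}]
Sample each vertex independently with probability $t/(4d)$. Discard a sampled vertex if its sampled earlier neighbours number more than $t$, or contain a copy of $K_{r-1}$. Given that the vertex is sampled, these events have probability at most $1/4$ and $4^{-(r-1)}$ respectively, by Markov's inequality. So each vertex remains with probability at least $t/(8d)$. The remaining graph is $K_r$-free and $t$-degenerate, and we take a random independent set in it from Theorem~\ref{thm:frac}.
\end{proof}

\section{Related research and open problems}\label{sec:further}

\subsection{Fractional colouring}

We have not tried to optimise the constants in Theorem~\ref{thm:frac}. It would be interesting to know whether $F_r(d)\log^{(r-2)}(d)/d$ converges for each fixed $r$, and how the limit depends on $r$.

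The graphs in our proof of the lower bound are very large, and they contain large complete bipartite subgraphs. By~\cite{Ope26}, for fixed $r\ge4$ any graph that comes within a constant factor of $F_r(d)$ must have maximum degree far greater than $d$. How many vertices does such a graph need?

\subsection{List and correspondence colouring}

Theorem~\ref{thm:list} matches the fractional bound up to a constant factor when $n\le\exp(d^{1-\varepsilon})$ for some fixed $\varepsilon>0$. We do not know whether it is tight in this range when $r\ge4$.

The order of the graph enters the proof only through union bounds, so one may hope to replace $n$ by the maximum degree. The difficulty is that the process in Lemma~\ref{lem:main} has dependencies of unbounded range. One may also ask for the same bound for correspondence colouring, where the colours can no longer be sampled independently of each other.

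\subsection{The smallest examples}

Theorem~\ref{thm:order} leaves a factor of $\log^3d$ in the exponent. Is $\log f_r(d)=\Theta_r(d)$? Our construction joins graphs with edges to independent sets, so it creates triangles and says nothing about $f_3(d)$. In the other direction, our constant $c_r$ is the reciprocal of a tower of height about $r$. Theorem~\ref{thm:frac} shows that a tower is unavoidable for fractional colouring, but it may be avoidable when the aim is to save just one colour.

\begin{thebibliography}{99}

\bibitem{ADN26}
P.~Allen, A.~Dhawan, and J.~A. Noel.
Sharp bounds for the fractional chromatic number of high-girth $d$-degenerate graphs.
2026, arXiv:2607.26271.

\bibitem{AKS99}
N.~Alon, M.~Krivelevich, and B.~Sudakov.
Coloring graphs with sparse neighborhoods.
\emph{J. Combin. Theory Ser. B}, 77:73--82, 1999.

\bibitem{ACC21}
N.~R. Aravind, S.~Cambie, W.~Cames van Batenburg, R.~de Joannis de Verclos, R.~J. Kang, and V.~Patel.
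Structure and colour in triangle-free graphs.
\emph{Electron. J. Combin.}, 28, 2021, arXiv:1912.13328.

\bibitem{BGG18}
N.~Bansal, A.~Gupta, and G.~Guruganesh.
On the Lov\'asz theta function for independent sets in sparse graphs.
\emph{SIAM J. Comput.}, 47:1039--1055, 2018.

\bibitem{BFSSZ26}
D.~Brada\v{c}, J.~Fox, R.~Steiner, B.~Sudakov, and S.~Zhang.
Coloring small locally sparse degenerate graphs and related problems.
2026, arXiv:2601.15245.

\bibitem{CdKP20}
W.~Cames van Batenburg, R.~de Joannis de Verclos, R.~J. Kang, and F.~Pirot.
Bipartite induced density in triangle-free graphs.
\emph{Electron. J. Combin.}, 27(2.34), 2020.

\bibitem{DDMNS26}
E.~Davies, A.~Dhawan, A.~Methuku, H.~Nguyen, and J.~Seo.
Fractional colorings of $K_r$-free graphs with local demands.
2026, arXiv:2611.04297.

\bibitem{DI22}
E.~Davies and F.~Illingworth.
The $\chi$-Ramsey problem for triangle-free graphs.
\emph{SIAM J. Discrete Math.}, 36:1124--1134, 2022.

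\bibitem{Des54}
B.~Descartes.
Solution to advanced problem no.~4526.
\emph{Amer. Math. Monthly}, 61:352, 1954.

\bibitem{Dha26}
A.~Dhawan.
Fractional coloring via entropy.
Preprint, 2026.

\bibitem{DK17}
Z.~Dvo\v{r}\'ak and K.~Kawarabayashi.
Triangle-free graphs of tree-width $t$ are $\lceil(t+3)/2\rceil$-colorable.
\emph{European J. Combin.}, 66:95--100, 2017.

\bibitem{Har19}
D.~G. Harris.
Some results on chromatic number as a function of triangle count.
\emph{SIAM J. Discrete Math.}, 33:546--563, 2019.

\bibitem{JLR00}
S.~Janson, T.~{\L}uczak, and A.~Ruci\'nski.
\emph{Random Graphs}.
Wiley, New York, 2000.

\bibitem{Joh96a}
A.~Johansson.
Asymptotic choice number for triangle free graphs.
DIMACS technical report, 1996.

\bibitem{Joh96b}
A.~Johansson.
The choice number of sparse graphs.
Unpublished manuscript, 1996.

\bibitem{Kim95}
J.~H. Kim.
The Ramsey number $R(3,t)$ has order of magnitude $t^2/\log t$.
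\emph{Random Structures Algorithms}, 7:173--207, 1995.

\bibitem{Mar25}
A.~Martinsson.
Triangle-free $d$-degenerate graphs have small fractional chromatic number.
Preprint, 2025.

\bibitem{Mol19}
M.~Molloy.
The list chromatic number of graphs with small clique number.
\emph{J. Combin. Theory Ser. B}, 134:264--284, 2019.

\bibitem{Ope26}
OpenAI.
Correspondence coloring graphs with a forbidden clique.
Preprint, 2026, \url{https://github.com/openai/math}.

\bibitem{Zyk49}
A.~A. Zykov.
On some properties of linear complexes.
\emph{Mat. Sbornik N.S.}, 24(66):163--188, 1949.

\end{thebibliography}
\end{document}
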